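\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{CHthm}{The Cochran--Harvey Theorem}
\newtheorem*{intromain}{Theorem \ref{main}}
\newtheorem*{intromalcev}{Corollary \ref{malcev}}
\newtheorem*{introcounter}{Theorem \ref{counter}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\G}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\p}{\partial}
\newcommand{\tf}[2]{#1^{(#2)}_{H}}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}

\begin{document}

\title{Homology and derived series: arbitrary targets and all ordinals}
\author{Claude}
\date{Autonomous unpublished manuscript}

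\begin{abstract}
Cochran and Harvey proved that a rationally $2$--connected homomorphism from a finitely generated group to a finitely related group is injective modulo each term of the torsion-free derived series, up to the ordinal $\omega$. We prove this for an arbitrary target group and for every ordinal. When the target is finitely generated, an isomorphism of Malcev completions suffices. We also show that the underlying theorem on twisted homology fails for locally indicable coefficient groups. The example disproves Jaikin-Zapirain's conjecture that Hughes-free division rings are universal.
\end{abstract}

\maketitle

\section{Introduction}

Stallings \cite{St} proved that a homomorphism which is bijective on $H_1(-;\Q)$ and surjective on $H_2(-;\Q)$ is injective modulo each term $\gamma^r_k$ of the rational lower central series. His theorem applies to all groups, and so does its refinement by Dwyer \cite{Dw}. The corresponding statement for the derived series is false. A substitute is provided by Harvey's \emph{torsion-free derived series} \cite{Ha}. Here $\tf G0=G$, and $\tf Gn/\tf G{n+1}$ is the abelianization of $\tf Gn$ modulo its $\Z[G/\tf Gn]$--torsion. We write $r_n(G)$ for the rank of this module.

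\begin{CHthm}[{\cite[Theorem 4.1]{CH1}}]
Suppose that $A$ is finitely generated, that $B$ is finitely related, and that $\phi\colon A\to B$ is injective on $H_1(-;\Q)$ and surjective on $H_2(-;\Q)$. Then $\phi$ induces monomorphisms $A/\tf An\to B/\tf Bn$ for $n\le\omega$. If $\phi$ is bijective on $H_1(-;\Q)$, then $r_n(A)=r_n(B)$ for all finite $n$.
\end{CHthm}

The hypothesis on $H_2$ was weakened in \cite[Theorem 2.1]{CH2}, which is the closest result to ours. There, and in the later treatments \cite{Cha,CH3}, the target is still finitely related. Cha and Orr \cite{CO} obtained injectivity theorems for other series, defined by localization.

The condition on $A$ cannot be omitted \cite[Remark 4.7]{CH1}. We show that injectivity requires no condition on $B$. We also continue the series beyond $\omega$, which was left undone in \cite{CH1} because the group rings involved are no longer Ore domains.

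\begin{intromain}
Let $A$ be finitely generated and let $B$ be any group. Suppose that $\phi\colon A\to B$ is injective on $H_1(-;\Q)$ and surjective on $H_2(-;\Q)$. Then, for every ordinal $\alpha$, $\phi$ induces a monomorphism $A/\tf A\alpha\to B/\tf B\alpha$. For finite $n$ we have $r_n(A)\le r_n(B)$, with equality if $B$ is finitely generated and $\phi$ is bijective on $H_1(-;\Q)$.
\end{intromain}

Equality of ranks can fail for infinitely generated $B$ \cite[Remark 4.8]{CH1}, so neither of the remaining finiteness conditions can be dropped. The transfinite part rests on the fact that the extended series of a finitely generated group stabilizes at $\omega$ (Theorem~\ref{omega}). For our definition of the later terms, this answers a question in \cite[Example 2.11]{CH1}.

The proof in \cite{CH1} shows that $H_1(A;\K)\to H_1(B;\K)$ is injective whenever $\K$ is the division ring of fractions of a poly-(torsion-free abelian), or PTFA, coefficient group. That statement is false for general $B$, already for the Klein bottle group (Remark~\ref{klein}). Our argument uses the fact that the factors of Harvey's series are torsion-free \emph{as modules}. This places the relevant group rings inside rings of generalized power series, where a cocycle can be trivialized one degree at a time.

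Theorem~\ref{dwyer} removes the condition on $B$ from the injectivity theorem of \cite{CH2} as well. For finitely generated $B$ it weakens the hypothesis on $H_2$ further, so that the conclusion of Stallings' theorem already implies that of Cochran and Harvey.

\begin{intromalcev}
Let $\phi\colon A\to B$ be a homomorphism of finitely generated groups that induces an isomorphism of Malcev completions. Then $\phi$ induces monomorphisms $A/\tf A\alpha\to B/\tf B\alpha$ for all $\alpha$, and $r_n(A)=r_n(B)$ for all finite $n$.
\end{intromalcev}

One may also keep $B$ finitely presented and enlarge the class of coefficient groups. The natural candidate is the class of locally indicable groups. The lemma of Strebel \cite{Str} used in \cite{CH1} holds for them \cite{HS}, and their rational group algebras have canonical, \emph{Hughes-free}, division rings of fractions \cite{Hu,JL}. The extension would follow from Jaikin-Zapirain's conjecture that these division rings are universal \cite[Conjecture 1]{JZ}. Universality is known for residually (locally indicable amenable) groups \cite{JZ} and for locally indicable $3$--manifold groups \cite{SP}. The next theorem shows that the conjecture and the extension are both false (Corollaries~\ref{notuniversal} and~\ref{nottwisted}).

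\begin{introcounter}
There are a finitely presented locally indicable group $\G$ and a $12\times12$ matrix $X$ over $\Z\G$, whose augmentation is the identity matrix, such that $X$ becomes singular under every homomorphism from $\Z\G$ to a division ring that is injective on $\G$.
\end{introcounter}

\section{The torsion-free derived series}

In this section we describe Harvey's series by derivations, extend it to all ordinals, and prove two facts about finitely generated groups.

A group is \emph{locally indicable} if each non-trivial finitely generated subgroup maps onto $\Z$. For such a group $\G$ let $\K(\G)$ be the Hughes-free division ring of fractions of $\Q\G$. It exists by \cite[Corollary 1.4]{JL} and is unique by \cite{Hu}, and an inclusion $\La\subset\G$ extends to an inclusion $\K(\La)\subset\K(\G)$. If $\G$ is PTFA then $\Q\G$ is a two-sided Ore domain and $\K(\G)$ is its classical ring of fractions. In that case $\K(\G)$ is flat, and hence every $\K(\G)$--vector space is an injective $\Q\G$--module. A division ring of fractions of a ring $R$ is \emph{universal} if each matrix over $R$ has at least as large a rank there as under any homomorphism from $R$ to a division ring.

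Modules are left modules unless we say otherwise. A \emph{derivation} $d\colon G\to V$ is a function with $d(gh)=d(g)+g\,d(h)$. Given $G\to\G$, the derivations into $\K(\G)$ form a right vector space $\Der(G;\K(\G))$. Throughout, $G_\alpha$ denotes $G/\tf G\alpha$.

\begin{defn}
Put $\tf G0=G$, take intersections at limit ordinals, and put
\[
\tf G{\alpha+1}=\{x\in\tf G\alpha \mid d(x)=0\text{ for all }d\in\Der(G;\K(G_\alpha))\}.
\]
\end{defn}

The following form of the Magnus embedding shows that the recursion makes sense.

\begin{prop}\label{magnus}
Each $\tf G\alpha$ is normal, each $G_\alpha$ is locally indicable, and $G_{\alpha+1}$ embeds in $N\rtimes G_\alpha$ for some $\K(G_\alpha)$--vector space $N$. For $\alpha\le\omega$ the series is Harvey's, and $G_n$ is PTFA for finite $n$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{magnus}]
Let $I(G)$ be the augmentation ideal of $\Z G$, and put $N=\K(G_\alpha)\otimes_{\Z G}I(G)$ and $\delta(g)=1\otimes(g-1)$. The derivations $G\to\K(G_\alpha)$ are the composites of $\delta$ with linear functionals on $N$. Therefore $\tf G{\alpha+1}$ is the kernel of the homomorphism $G\to N\rtimes G_\alpha$ given by $g\mapsto(\delta(g),g)$. Local indicability passes to extensions, products and subgroups, so the first sentence follows by induction.

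For finite $n$, the group $G_n$ is PTFA since each $N$ is torsion-free abelian. The abelianization $M$ of $\tf Gn$ embeds in $\Z G_n\otimes_{\Z G}I(G)$ by $x\mapsto1\otimes(x-1)$. By flatness $\K(G_n)\otimes M$ embeds in $N$. The kernel of $M\to\K(G_n)\otimes M$ is the torsion submodule, so we recover Harvey's definition.
\end{proof}

In particular $r_n(G)=\dim H_1(G;\K(G_n))$. For finite $\alpha$ the next lemma is due to Harvey \cite[Proposition 2.3]{CH1}.

\begin{lem}\label{functorial}
If $\phi\colon A\to B$ induces a monomorphism $A_\alpha\to B_\alpha$, then $\phi(\tf A{\alpha+1})\subset\tf B{\alpha+1}$.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{functorial}]
Let $d\in\Der(B;\K(B_\alpha))$. As a left $\K(A_\alpha)$--module, $\K(B_\alpha)$ is free. Each coordinate of $d\phi$ lies in $\Der(A;\K(A_\alpha))$, and so vanishes on $\tf A{\alpha+1}$.
\end{proof}

When a group $\G$ is understood, $I$ denotes the augmentation ideal of $\Q\G$. We put $V_k=\Q\G/I^k$ and, for $k\ge1$, $U_k=1+I/I^k$. The group $\G$ acts on $V_k$ through $U_k$, and for $j\le k$ the group $(V_j)^r\rtimes U_k$ is torsion-free nilpotent.

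\begin{prop}\label{rtfn}
If $G$ is finitely generated and $n$ is finite, then $G_n$ is residually torsion-free nilpotent and $\bigcap_kI^k=0$ in $\Q G_n$.
\end{prop}

\begin{proof}[Proof of Proposition~\ref{rtfn}]
Jennings \cite{Je} proved that $\bigcap I^k=0$ for finitely generated torsion-free nilpotent groups. The first assertion therefore implies the second, because the support of an element of $\Q G_n$ then injects into such a quotient.

Assume both assertions for $\G=G_n$. Since $G$ is finitely generated, $\Der(G;\K(\G))$ has a finite basis $d_1,\dots,d_r$. Multiplying on the right by a common denominator of their values on generators, we may assume that the $d_i$ take values in $\Q\G$. They embed $G_{n+1}$ in $(\Q\G)^r\rtimes\G$. A non-trivial element of the latter group survives either in $\G$ or in some $(V_k)^r\rtimes U_k$.
\end{proof}

\begin{thm}\label{omega}
If $G$ is finitely generated, then $\tf G\alpha=\tf G\omega$ for all $\alpha\ge\omega$.
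\end{thm}

\begin{proof}[Proof of Theorem~\ref{omega}]
Put $\G=G_\omega$. The kernels of the maps $\G\to G_n$ form a chain with trivial intersection, and the $G_n$ are locally indicable and amenable. In this situation \cite[Theorem 1.2 and Corollary 1.3]{JZ} state that the rank over $\K(\G)$ of a finite matrix $M$ over $\Q\G$ is the limit of its ranks over the $\K(G_n)$, and that $\K(\G)$ is universal. Hence
\[
\rank_{\K(\G)}M=\max_n\,\rank_{\K(G_n)}M.
\]
Taking the maximum over finite submatrices, we obtain the same formula when $M$ has finitely many columns and infinitely many rows. Apply it to the Fox matrix of a presentation, on finitely many generators, of $E=G$ or $E=\G$. This gives
\[
\dim\Der(E;\K(\G))=\min_n\,\dim\Der(E;\K(G_n)).
\]
Every derivation $G\to\K(G_n)$ kills $\tf G{n+1}$ and so factors through $\G$. Thus the right side is the same for both choices of $E$. It follows that every derivation $G\to\K(\G)$ factors through $\G$, that is, $\tf G{\omega+1}=\tf G\omega$.
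\end{proof}

\section{Topological applications}

We record some consequences of Theorems~\ref{main} and~\ref{dwyer}, which are proved in the next section.

\begin{cor}\label{spaces}
Let $Y\to Y'$ be a map of connected CW complexes that is injective on $H_1(-;\Q)$ and surjective on $H_2(-;\Q)$. Put $A=\pi_1(Y)$ and $B=\pi_1(Y')$. If $A$ is finitely generated, then $A/\tf A\alpha$ embeds in $B/\tf B\alpha$ for all $\alpha$.
\end{cor}

\begin{proof}
By Hopf's theorem $H_2(Y';\Q)$ maps onto $H_2(B;\Q)$, so Theorem~\ref{main} applies.
\end{proof}

For example, let $Y$ be the complement of a tame link and $Y'$ the complement of an $I$--equivalence starting at that link; compare \cite[Corollary 3.3]{CH1}. The $I$--equivalence may be wild, and nothing has to be known about a presentation of $\pi_1(Y')$. Similarly, Theorem~\ref{main} applies to the map from a finitely generated group to its $H\Z$-- or $H\Q$--localization in the sense of Bousfield \cite{Bo}.

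\begin{cor}\label{malcev}
Let $\phi\colon A\to B$ be a homomorphism of finitely generated groups that induces an isomorphism of Malcev completions. Then $\phi$ induces monomorphisms $A/\tf A\alpha\to B/\tf B\alpha$ for all $\alpha$, and $r_n(A)=r_n(B)$ for all finite $n$.
\end{cor}

\begin{proof}
The hypothesis says that $\phi$ induces isomorphisms on $(\gamma^r_k/\gamma^r_{k+1})\otimes\Q$ for all $k$. Put
\[
\Phi_k(B)=\ker\bigl(H_2(B;\Q)\to H_2(B/\gamma^r_kB;\Q)\bigr).
\]
By the rational form of Dwyer's theorem \cite[Theorem 3.1]{CH2}, $H_2(A;\Q)$ maps onto $H_2(B;\Q)/\Phi_k(B)$ for all $k$. So case (b) of Theorem~\ref{dwyer} holds for every $n$.
\end{proof}

\begin{cor}
Let $G$ be the group of an $m$--component link in $S^3$ all of whose $\overline\mu$--invariants vanish. Then $r_n(G)=m-1$ for all $n\ge1$.
\end{cor}

\begin{proof}
By \cite{Mi}, a meridian map from the free group $F$ of rank $m$ induces isomorphisms on all lower central quotients. Hence $r_n(G)=r_n(F)$. For $n\ge1$ we have $H_0(F;\K(F_n))=0$, and the Euler characteristic gives $r_n(F)=m-1$.
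\end{proof}

Thus Harvey's ranks cannot obstruct a link from being slice once its Milnor invariants vanish.

\section{Proof of the Main Theorem}

\begin{thm}\label{main}
Let $A$ be finitely generated and let $B$ be any group. Suppose that $\phi\colon A\to B$ is injective on $H_1(-;\Q)$ and surjective on $H_2(-;\Q)$. Then, for every ordinal $\alpha$, $\phi$ induces a monomorphism $A/\tf A\alpha\to B/\tf B\alpha$. For finite $n$ we have $r_n(A)\le r_n(B)$, with equality if $B$ is finitely generated and $\phi$ is bijective on $H_1(-;\Q)$.
\end{thm}

If $\phi$ is onto, these monomorphisms are of course isomorphisms. Theorem~\ref{main} is contained in case (a) of the following result.

\begin{thm}\label{dwyer}
Let $A$ be finitely generated, let $\phi\colon A\to B$ be injective on $H_1(-;\Q)$, and let $n\ge0$. Let $\Psi\subset H_2(B;\Q)$ be spanned by the images of $H_2(A;\Q)$ and $H_2(\tf Bn;\Q)$. Assume that either
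\begin{enumerate}
\item[(a)] $\Psi=H_2(B;\Q)$, or
\item[(b)] $B$ is finitely generated and $\Psi+\Phi_k(B)=H_2(B;\Q)$ for every $k$.
\end{enumerate}
Then $\phi$ induces monomorphisms $A_m\to B_m$ for $m\le n+1$. For $m\le n$ we have $r_m(A)\le r_m(B)$, with equality if $B$ is finitely generated and $\phi$ is bijective on $H_1(-;\Q)$. If the hypotheses hold for every $n$, then $\phi$ induces monomorphisms $A_\alpha\to B_\alpha$ for all ordinals $\alpha$.
\end{thm}

The rank count in \cite{CH1} needs a finitely generated chain group. We replace it by the following variant of Strebel's condition \cite{Str}, in which the modules may have any rank.

\begin{defn}\label{defS}
A group $\G$ has \emph{property} (S) if the following holds. Let
\[
M_2\xrightarrow{\p_2}M_1\xrightarrow{\p_1}M_0
\]
be a complex of free $\Q\G$--modules such that $\Q\otimes_{\Q\G}M_*$ is exact in the middle. Then every homomorphism $c\colon M_1\to\Q\G$ with $c\,\p_2=0$ vanishes on $\ker\p_1$.
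\end{defn}

\begin{prop}\label{hasS}
For every group $G$ and every finite $n$, the group $G_n$ is bi-orderable and has property \textup{(S)}.
\end{prop}

\begin{prop}\label{extend}
Let $A$ be finitely generated, let $\phi\colon A\to B$ be injective on $H_1(-;\Q)$, and let $\psi\colon B\to\G$ with $\G$ PTFA. Let $\Psi\subset H_2(B;\Q)$ be spanned by the images of $H_2(A;\Q)$ and $H_2(\ker\psi;\Q)$. Assume that either
\begin{enumerate}
\item[(a)] $\G$ has property \textup{(S)} and $\Psi=H_2(B;\Q)$, or
\item[(b)] $\bigcap I^k=0$ in $\Q\G$ and $\Psi+\Phi_k(B)=H_2(B;\Q)$ for every $k$.
\end{enumerate}
Then $\Der(B;\K(\G))\to\Der(A;\K(\G))$ is onto. Equivalently, the map $H_1(A;\K(\G))\to H_1(B;\K(\G))$ is injective.
\end{prop}

The two conclusions are equivalent because principal derivations always extend, and $H^1$ is dual to $H_1$ over a division ring. We deduce the theorem first and prove the propositions afterwards.

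\begin{proof}[Proof of Theorem~\ref{dwyer}]
Suppose that $m\le n$ and that $\phi$ induces a monomorphism $A_m\to B_m$, as it does for $m=0$. Put $\K=\K(B_m)$. Since $\tf Bn\subset\tf Bm$, Proposition~\ref{extend} applies to $B\to B_m$: use Proposition~\ref{hasS} in case (a) and Proposition~\ref{rtfn} in case (b).

By Lemma~\ref{functorial}, $\phi$ induces a map $A_{m+1}\to B_{m+1}$. Its kernel lies in $\tf Am/\tf A{m+1}$. If $a\in\tf Am\setminus\tf A{m+1}$, then some derivation $A\to\K(A_m)\subset\K$ is non-zero on $a$. It extends to $B$, so $\phi(a)\notin\tf B{m+1}$. Thus $A_{m+1}\to B_{m+1}$ is injective, and the induction continues.

By extension of scalars $\dim H_1(A;\K)=r_m(A)$, so Proposition~\ref{extend} also gives $r_m(A)\le r_m(B)$. Now let $B$ be finitely generated and $\phi$ bijective on $H_1(-;\Q)$. For equality it suffices to show that a derivation $d\colon B\to\K$ with $d\phi=0$ is zero. After clearing denominators, $d$ has values in $\Q B_m$. If its values lie in $I^k$, then modulo $I^{k+1}$ it is a homomorphism from $B$ to a rational vector space that vanishes on $\phi(A)$. Such a homomorphism is zero. Hence the values lie in $\bigcap I^k$, which is zero by Proposition~\ref{rtfn}.

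Finally, suppose that the hypotheses hold for every $n$. The equation $\phi^{-1}(\tf B\alpha)=\tf A\alpha$ holds for finite $\alpha$ and passes to limit ordinals. If it holds for some $\alpha\ge\omega$, then Lemma~\ref{functorial} and Theorem~\ref{omega} give
\[
\tf A{\alpha+1}\subset\phi^{-1}(\tf B{\alpha+1})\subset\phi^{-1}(\tf B\alpha)=\tf A\alpha=\tf A{\alpha+1}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{extend}]
Realize $\phi$ by an inclusion $Y_A\subset Y_B$ of aspherical CW complexes with a single $0$--cell. Write $C_*$ for cellular chains with coefficients in $\Q\G$. Derivations of $A$ or $B$ into a $\Q\G$--module are then the same as cellular $1$--cocycles.

Let $d\in\Der(A;\K(\G))$. As $A$ is finitely generated, we may multiply on the right by a common denominator and assume that $d$ has values in $\Q\G$. It is enough to prove
\begin{equation}\label{star}
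d\bigl(C_1(Y_A)\cap\p C_2(Y_B)\bigr)=0.
\end{equation}
Indeed, there is then a homomorphism on $C_1(Y_A)+\p C_2(Y_B)$ equal to $d$ on the first summand and to zero on the second. Since $\K(\G)$ is injective, it extends to a cocycle $C_1(Y_B)\to\K(\G)$.

\emph{Case} (a). Put $M_1=C_2(Y_B,Y_A)$ and $M_0=C_1(Y_B,Y_A)$. Let $M_2$ be a free module mapping onto the $2$--cycles in $C_2(Y_B)$, and thence to $M_1$. The middle homology of $\Q\otimes M_*$ is the cokernel of
\[
H_2(Y_B;\Q\G)\longrightarrow H_2(Y_B;\Q)\longrightarrow H_2(Y_B,Y_A;\Q).
\]
The image of the first map contains that of $H_2(\ker\psi;\Q)$. The second map kills the image of $H_2(A;\Q)$, and it is onto because $\phi$ is injective on $H_1(-;\Q)$. So the cokernel is zero.

Extend $d$ by zero to a cochain $\tilde d\colon C_1(Y_B)\to\Q\G$. Then $\tilde d\,\p$ vanishes on $C_2(Y_A)$ and on $2$--cycles, so it induces $c\colon M_1\to\Q\G$ with $c\,\p_2=0$. If $y\in C_2(Y_B)$ and $\p y\in C_1(Y_A)$, then $y$ represents an element of $\ker\p_1$. Property (S) gives $d(\p y)=c(y)=0$, which is \eqref{star}.

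\emph{Case} (b). We use the obstruction argument of Stallings and Dwyer to find derivations $d_k\colon B\to V_k$ with $d_k\phi\equiv d\pmod{I^k}$. The existence of $d_k$ puts the left side of \eqref{star} inside $I^k$, so this will finish the proof.

Start with $d_0=0$. Given $d_k$, consider the homomorphism $\rho=(d_k,\psi)\colon B\to V_k\rtimes U_{k+1}$ and the central extension
\[
0\longrightarrow I^k/I^{k+1}\longrightarrow V_{k+1}\rtimes U_{k+1}\longrightarrow V_k\rtimes U_{k+1}\longrightarrow1.
\]
The obstruction to lifting $\rho$ lies in $H^2(B;I^k/I^{k+1})=\Hom(H_2(B;\Q),I^k/I^{k+1})$. It vanishes on the image of $H_2(A;\Q)$, since $d$ provides a lift of $\rho\phi$. It vanishes on the image of $H_2(\ker\psi;\Q)$, since $\rho(\ker\psi)\subset V_k$ and $V_{k+1}\to V_k$ has a $\Q$--linear section. It vanishes on $\Phi_j(B)$ for large $j$, since the target of $\rho$ is torsion-free nilpotent. Hence it is zero, and $d_k$ lifts to a derivation $d'\colon B\to V_{k+1}$.

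Modulo $I^{k+1}$, the difference $d'\phi-d$ is a homomorphism $A\to I^k/I^{k+1}$. By the hypothesis on $H_1$ it extends to a homomorphism on $B$. Subtracting this from $d'$ gives $d_{k+1}$.
\end{proof}

It remains to prove Proposition~\ref{hasS}. Let $\La$ be a bi-ordered group. By Neumann's lemma \cite{Ne}, if $\Omega,\Omega'\subset\La$ are well-ordered then so is $\Omega\Omega'$, and each element of $\La$ has only finitely many expressions $gh$ with $g\in\Omega$ and $h\in\Omega'$. The formal series $\sum a_gg$ with rational coefficients and well-ordered support form the Malcev--Neumann division ring $\Q((\La))$. The group $\La$ acts on it by left multiplication.

\begin{lem}\label{key}
Let $\La$ be a bi-ordered PTFA group with property \textup{(S)}, let $J$ be any set, and put $N=\bigoplus_J\Q((\La))$. Then $W=N\rtimes\La$ is bi-orderable and has property \textup{(S)}.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{key}]
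Order $\Q((\La))$ by the sign of the coefficient at the least element of the support. Order $N$ lexicographically, using any total order on $J$. This order is $\La$--invariant, so $W$ is bi-orderable. We prove (S) in three steps.

\smallskip
\emph{Step 1: a ring containing $\Q W$.} Take commuting variables $u_{i,p}$, where $i\in J$ and $p\in\La$, and call $p$ the \emph{position} of $u_{i,p}$. Let $\La$ act on monomials by $g\cdot u_{i,p}=u_{i,gp}$. For $k\ge0$ let $R_k$ consist of the formal sums
\[
r=\sum_{\mu,g}r(\mu,g)\,\mu g,\qquad r(\mu,g)\in\Q,
\]
over monomials $\mu$ of degree $k$ and elements $g\in\La$, subject to one condition: there is a well-ordered set $\Omega_r\subset\La$ that contains $g$ and all positions occurring in $\mu$ whenever $r(\mu,g)\ne0$.

Multiply by the rule $(\mu g)(\nu h)=\mu(g\cdot\nu)\,gh$. A term $\lambda f$ of a product $rs$ receives finitely many contributions. For there are finitely many ways to write $f=gh$ with $g\in\Omega_r$ and $h\in\Omega_s$, and $\lambda$ has finitely many factorizations. We may take $\Omega_{rs}=\Omega_r\cup\Omega_r\Omega_s$. The same finiteness holds for triple products, so $R=\prod_{k\ge0}R_k$ is an associative ring. Since $R_0=\Q((\La))$ contains $\K(\La)$, each $R_k$ is a right $\K(\La)$--vector space. In particular $R_k$ is an injective right $\Q\La$--module.

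Let $T_k\subset R_k$ consist of the sums in which only $g=1$ occurs. Then $T=\prod T_k$ is a commutative subring. Embed $N$ in $T_1$ by sending $(\sum_pa_{i,p}\,p)_{i\in J}$ to $\sum a_{i,p}u_{i,p}$. Conjugation by $g\in\La$ in $R$ induces the given action on $N$. So $(x,g)\mapsto\exp(x)g$ defines a ring homomorphism $\Q W\to R$.

This homomorphism is injective provided that the elements $\exp(x)$, $x\in N$, are linearly independent over $\Q$. Given finitely many distinct $x$, set all but finitely many variables equal to zero in such a way that they remain distinct. They become distinct linear forms, and the exponentials of distinct linear forms are linearly independent power series. We therefore regard $\Q W$ as a subring of $R$. The component $w_j\in R_j$ of any $w\in\Q W$ is a finite sum of elements $tg$ with $t\in T_j$ and $g\in\La$.

\smallskip
\emph{Step 2: a finiteness property.} Let $R_k'\subset R_k$ consist of those $r$ such that, for each $\mu$, only finitely many $g$ have $r(\mu,g)\ne0$. This is a right $\Q\La$--submodule containing $T_k$. The maps
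\[
\pi_\mu\colon R_k'\to\Q\La,\qquad \pi_\mu(r)=\sum_gr(\mu,g)\,g,
\]
are right $\Q\La$--linear and jointly injective. We claim that
\begin{equation}\label{finite}
R_{k-j}\,T_j\subset R_k'\qquad\text{for }1\le j\le k.
\end{equation}
Let $r\in R_{k-j}$ and $t\in T_j$, and fix a monomial $\lambda$. If $\lambda g$ occurs in $rt$, then $g\in\Omega_r$ and $\lambda=\mu(g\cdot\nu)$ for some $\nu$ occurring in $t$. Since $j\ge1$, the monomial $\nu$ contains a variable, with position $p\in\Omega_t$ say. Then $gp$ is one of the finitely many positions in $\lambda$. Neumann's lemma leaves finitely many possibilities for $g$, which proves \eqref{finite}.

\smallskip
\emph{Step 3: successive approximation.} The involution of a group ring exchanges left and right modules, so we may use right modules in (S). Let $M_*$ and $c\colon M_1\to\Q W$ be as in Definition~\ref{defS}, and let $\{e_\beta\}$ be a basis of $M_0$. We construct $\Q W$--linear maps $h_j\colon M_0\to R$, with $h_j(e_\beta)\in R_j$ for all $\beta$, such that
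\[
c_k=c-(h_0+\dots+h_{k-1})\p_1
\]
has values in $R_{\ge k}=\prod_{j\ge k}R_j$. For $k=0$ there is nothing to do.

Suppose that $h_0,\dots,h_{k-1}$ have been found. Put $\overline M_*=M_*\otimes_{\Q W}\Q\La$. The group $N$ acts trivially on $R_{\ge k}/R_{\ge k+1}=R_k$. Hence the degree $k$ part of $c_k$ induces a $\Q\La$--linear map $\overline c_k\colon\overline M_1\to R_k$, and $\overline c_k\overline\p_2=0$. If $y\in M_1$ and $\p_1y=\sum_\beta e_\beta w_\beta$, then
\[
\overline c_k(\overline y)=c(y)_k-\sum_\beta\sum_{j<k}h_j(e_\beta)\,(w_\beta)_{k-j}.
\]
This is a finite sum, and by Step 1 and \eqref{finite} all its terms lie in $R'_k$.

The complex $\overline M_*\otimes_{\Q\La}\Q=M_*\otimes_{\Q W}\Q$ is exact in the middle. Applying property (S) for $\La$ to each $\pi_\mu\overline c_k$, we find that $\overline c_k$ vanishes on $\ker\overline\p_1$. As $R_k$ is injective, $\overline c_k=\overline h\,\overline\p_1$ for some $\Q\La$--linear map $\overline h\colon\overline M_0\to R_k$. Define $h_k(e_\beta)=\overline h(\overline e_\beta)$. Then $c_{k+1}=c_k-h_k\p_1$ has values in $R_{\ge k+1}$, as required.

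If $z\in\ker\p_1$, then $c(z)=c_k(z)\in R_{\ge k}$ for every $k$. Hence $c(z)=0$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{hasS}]
The trivial group has (S). The property passes from a group $W$ to a subgroup $\G$: apply it to $\Q W\otimes_{\Q\G}M_*$ and $1\otimes c$, and use that $\Q\G\subset\Q W$.

Assume the proposition for $\La=G_n$, and fix a bi-order on $\La$. Since $\K(\La)\subset\Q((\La))$, every $\K(\La)$--vector space embeds equivariantly in some $\bigoplus_J\Q((\La))$. By Proposition~\ref{magnus}, $G_{n+1}$ is therefore a subgroup of a group $W$ as in Lemma~\ref{key}.
\end{proof}

The proofs of Theorems~\ref{main} and~\ref{dwyer} are now complete.

\begin{rem}\label{klein}
Property (S) cannot be omitted from Proposition~\ref{extend}(a). Let $\G=\langle x,t\mid txt^{-1}=x^{-1}\rangle$ and
\[
E=\langle t,y_0,y_1,\dots\mid y_i=y_{i+1}\,t\,y_{i+1}\,t^{-1}\rangle.
\]
Put $A=\G*\langle y_0\rangle$ and $B=\langle x\rangle\rtimes E$, where $t$ inverts $x$ and the $y_i$ centralize it. Let $\psi\colon B\to\G$ kill the $y_i$. The evident map $A\to B$ is bijective on $H_1(-;\Q)$.

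The group $E$ is the direct limit of the free groups on $t,y_i$, so $H_2(E;\Q)=0$. Let $\Q^-=H_1(\langle x\rangle;\Q)$. The first homology of the $i$th free group with coefficients in $\Q^-$ is spanned by $y_i$, which maps to $(1+t)y_{i+1}=0$. So $H_1(E;\Q^-)=0$, and the Hochschild--Serre spectral sequence gives $H_2(B;\Q)=0$. Yet the derivation $A\to\Q\G$ with $d(\G)=0$ and $d(y_0)=1$ has no extension $B\to\K(\G)$, since $d(xy_0)=x$ and $d(y_0x)=1$.
\end{rem}

\begin{rem}
Finite generation of $B$ cannot be omitted from Theorem~\ref{dwyer}(b) or Corollary~\ref{malcev}. Let $F$ be free of rank two, let $M=\K(F/F^{(1)})$, and put $B=M\rtimes F$. Since $[M,B]=M$, the inclusion $F\to B$ induces isomorphisms on all lower central quotients. We have $\tf B1=M\times F^{(1)}$ and $\tf B2=F^{(2)}$. The group $M$ embeds in $B_2$ and centralizes $F^{(2)}$, so the abelianization of $\tf B2$ is a torsion module. Hence $\tf B3=F^{(2)}$, whereas $\tf F3=F^{(3)}$ by \cite[Proposition 2.4]{CH1}.
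\end{rem}

\section{Locally indicable coefficient systems}

In this section we show that, even for finitely presented $A$ and $B$, the PTFA group in \cite[Proposition 4.3]{CH1} cannot be replaced by an arbitrary locally indicable group.

\begin{thm}\label{counter}
There are a finitely presented locally indicable group $\G$ and a $12\times12$ matrix $X$ over $\Z\G$, whose augmentation is the identity matrix, such that $X$ becomes singular under every homomorphism from $\Z\G$ to a division ring that is injective on $\G$.
\end{thm}

The construction has two familiar ingredients. Flows on a graph are fixed by Hashimoto's non-backtracking operator \cite{Has}, and this supplies a singular matrix. Relations of the kind used by Higman \cite{Hi} then allow us to rescale it so that its augmentation becomes the identity. Higman arranged his relations in a cycle. Ours follow the non-backtracking paths of a tree, which is why the group remains locally indicable.

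Let $\mathcal L=\{a,a^{-1},b,b^{-1}\}$. Call a pair $(m,\ell)\in\mathcal L^2$ \emph{reduced} if $m\ne\ell^{-1}$. There are twelve reduced pairs. Writing $y_m=m\,x_m\,m^{-1}$, we define
\[
\G=\bigl\langle\,a,\ b,\ x_\ell\ (\ell\in\mathcal L)\ \bigm|\ y_m^{-1}x_\ell\,y_m=x_\ell^2\ \text{ for all reduced }(m,\ell)\,\bigr\rangle.
\]

\begin{lem}\label{indicable}
The group $\G$ is locally indicable, and each $x_\ell$ is non-trivial.
\end{lem}

\begin{proof}[Proof of Lemma~\ref{indicable}]
Killing the $x_\ell$ retracts $\G$ onto the free group $F$ on $a,b$. Let $P$ be the kernel. To the directed edge $e$ from $w\ell^{-1}$ to $w$ in the Cayley tree of $F$ assign the element $x_e=wx_\ell w^{-1}$. Write $e\to f$ if $f$ starts where $e$ ends and is not the reverse of $e$. Then
\[
P=\langle\,x_e\mid x_f^{-1}x_ex_f=x_e^2\ \text{ whenever }e\to f\,\rangle.
\]
It suffices to show that $P$ is locally indicable and that all $x_e$ are non-trivial.

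The group $H=\langle h_0,h_1,\dots\mid h_{j+1}^{-1}h_jh_{j+1}=h_j^2\rangle$ is a union of iterated HNN extensions, so $h_0$ has infinite order. Let $e$ be an edge, with successors $f_1,f_2,f_3$. If there is a chain $f_i=g_0\to\dots\to g_j=g$, send $x_g$ to the element $h_j$ of the $i$th factor of $H*H*H$. Since we are in a tree, $g$ determines $i$ and $j$. Send all other generators to $1$. A relation $x_{g'}^{-1}x_gx_{g'}=x_g^2$ becomes either trivial or a relation of $H$, so this defines a homomorphism on $P$. It shows that $x_{f_1},x_{f_2},x_{f_3}$ freely generate a free subgroup. Every edge is a successor, so all the generators are non-trivial.

For a finite set $\mathcal E$ of directed edges, let $P_{\mathcal E}$ be presented by the generators $x_e$, $e\in\mathcal E$, and the relations among them in the list above. We show by induction on $|\mathcal E|$ that $P_{\mathcal E}$ is locally indicable. The relation $\to$ has no cycles, so some $e\in\mathcal E$ has no predecessor in $\mathcal E$. Put $\mathcal E'=\mathcal E\setminus\{e\}$. Then
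\[
P_{\mathcal E}=P_{\mathcal E'}*_CL,\qquad L=\langle\,x_e,\ x_f\mid x_f^{-1}x_ex_f=x_e^2\,\rangle,
\]
where $f$ runs over the successors of $e$ in $\mathcal E$ and $C$ is free on these $x_f$. Here $C$ embeds in $P_{\mathcal E'}$ by the preceding paragraph, and it is a retract of $L$.

The group $L$ is a multiple HNN extension of $\langle x_e\rangle$. It has a homomorphism to $\Z[\frac12]\rtimes\Z$ that is injective on $\langle x_e\rangle$ and therefore has free kernel. So $L$ is locally indicable. The kernel of the retraction $P_{\mathcal E}\to P_{\mathcal E'}$ that kills $x_e$ meets all conjugates of $P_{\mathcal E'}$ trivially. By Bass--Serre theory it is a free product of a free group and of subgroups of conjugates of $L$. Local indicability is preserved by free products and extensions, so $P_{\mathcal E}$ is locally indicable.

Finally, $P$ is the direct limit of the $P_{\mathcal E}$. Suppose that $g_1,\dots,g_r\in P$ generate a subgroup with finite abelianization. Then a positive power of each $g_i$ is a product of commutators of words in $g_1,\dots,g_r$. These finitely many equations hold for suitable preimages in some $P_{\mathcal E}$. The preimages generate a subgroup with finite abelianization, so they are trivial, and so are the $g_i$.
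\end{proof}

\begin{proof}[Proof of Theorem~\ref{counter}]
Index rows and columns by reduced pairs. Define $X$ by its action on row vectors:
\[
(vX)_{m\ell}=v_{m\ell}\,(1+x_\ell-y_m)-\sum_{k\ne m^{-1}}v_{km}\,m^{-1}(1-x_\ell^2).
\]
The element $1+x_\ell-y_m$ has augmentation $1$, and $1-x_\ell^2$ has augmentation $0$. So the augmentation of $X$ is the identity.

Let $\Z\G\to D$ be a homomorphism to a division ring that is injective on $\G$. In $D$ put
\[
c_{a^{-1}}=(a-1)^{-1},\quad c_{b^{-1}}=-(b-1)^{-1},\quad c_a=-c_{a^{-1}}a,\quad c_b=-c_{b^{-1}}b.
\]
Then $c_\ell=-c_{\ell^{-1}}\ell$ for all $\ell\in\mathcal L$, and
\[
\sum_{m\in\mathcal L}c_mm^{-1}=c_{a^{-1}}(a-1)+c_{b^{-1}}(b-1)=0.
\]
Removing the term $m=\ell^{-1}$ gives
\begin{equation}\label{flow}
c_\ell=\sum_{m\ne\ell^{-1}}c_mm^{-1}.
\end{equation}
For a reduced pair $(m,\ell)$, the relation $x_\ell y_m=y_mx_\ell^2$ gives, on expanding both sides,
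\begin{equation}\label{higman}
(x_\ell-1)(1+x_\ell-y_m)=(y_m-1)(1-x_\ell^2).
\end{equation}
Put $v_{m\ell}=c_mm^{-1}(x_\ell-1)$. By Lemma~\ref{indicable} every entry of $v$ is non-zero. Using \eqref{higman}, the definition of $y_m$, and \eqref{flow} in turn, we obtain
\begin{align*}
v_{m\ell}(1+x_\ell-y_m)&=c_mm^{-1}(y_m-1)(1-x_\ell^2)\\
&=c_m(x_m-1)\,m^{-1}(1-x_\ell^2)\\
&=\sum_{k\ne m^{-1}}v_{km}\,m^{-1}(1-x_\ell^2).
\end{align*}
Thus $vX=0$, and $X$ is singular over $D$.
\end{proof}

\begin{cor}\label{notuniversal}
For no field $k$ does $k\G$ have a universal division ring of fractions. In particular the Hughes-free division ring $\K(\G)$ is not universal, and \cite[Conjecture 1]{JZ} is false.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{notuniversal}]
The matrix $X$ has rank $12$ under the augmentation $k\G\to k$, and smaller rank over every division ring containing $k\G$.
\end{proof}

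\begin{cor}\label{nottwisted}
There are a finitely generated free group $A$, a finitely presented group $B$ with $H_2(B;\Z)=0$, a homomorphism $A\to B$ that is bijective on $H_1(-;\Z)$, and a coefficient system $\psi\colon B\to\G$, such that $H_1(A;\K(\G))\to H_1(B;\K(\G))$ is not injective.
\end{cor}

\begin{proof}[Proof of Corollary~\ref{nottwisted}]
Number the reduced pairs from $1$ to $12$. Let $A$ be free on the six generators of $\G$ and one more letter $z$, and take new letters $t_1,\dots,t_{12}$. Write each entry $X_{ij}$ as a sum of terms $\pm g$, with $g$ a word in the generators of $\G$. Let $w_i$ be the product, over all $j$ and all terms of $X_{ij}$, of the corresponding words $g\,t_j^{\pm1}g^{-1}$. Put
\[
B=\langle\,A,\ t_1,\dots,t_{12}\mid w_1=z,\ w_2=\dots=w_{12}=1\,\rangle,
\]
and let $\psi$ kill $z$ and the $t_j$.

The exponent sum of $t_j$ in $w_i$ is $\delta_{ij}$. So the inclusion of the wedge of circles for $A$ into the presentation complex of $B$ is an integral homology equivalence. This gives the assertions about $H_1(-;\Z)$ and $H_2(B;\Z)$.

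Every $d\in\Der(B;\K(\G))$ satisfies $d(w_i)=\sum_jX_{ij}\,d(t_j)$. With $v$ as in the proof of Theorem~\ref{counter},
\[
v_1\,d(z)=\sum_iv_i\,d(w_i)=\sum_j(vX)_j\,d(t_j)=0.
\]
Hence $d(z)=0$. Since $A$ is free, it has a derivation with $d(z)=1$, and this does not extend to $B$. By duality the map on $H_1(-;\K(\G))$ is not injective.
\end{proof}

\begin{rem}
The example refutes the universality assertion in \cite[Conjecture 1]{JZ}. It does not bear on the other assertion there, that Hughes-free division rings always exist. We also do not know whether a group as in Theorem~\ref{counter} can be bi-orderable.
\end{rem}

\end{document}
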